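# Sharp bounds for the approximation of convex sets by polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant in the exponent, how many half-spaces are needed to approximate an arbitrary convex set in $\mathbb R^n$. When the error $\varepsilon$ is the Gaussian measure of the symmetric difference, the answer is $(1/\varepsilon)^{\Theta(n)}$. This closes the gap between the bounds $2^{\Omega(\sqrt n)}$ and $2^{O(n\log n)}$ of De, Nadimpalli and Servedio. When the error is the relative volume of the symmetric difference, the answer is $(n/\varepsilon)^{\Theta(n)}$, although $2^{O(n)}$ half-spaces are known to suffice for the Euclidean ball at any fixed error. The proofs put exponential weights on the facets and evaluate the variance of the weighted normals by Stein's lemma, as is done in the aggregation of estimators.

## 1. Introduction

Replacing a convex set by a polyhedron is a basic operation in geometry, optimization and learning theory. Its cost is well understood when the dimension is fixed and the error tends to zero. The situation is different when the error is fixed, the dimension is large and the polyhedron may cross the boundary of the set. Errors of opposite signs can then compensate each other, and the ball admits surprisingly economical approximations. This paper determines how much of this economy extends to all convex sets.

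### 1.1. Historical remarks and motivation

For the Gaussian measure, the question was studied systematically by De, Nadimpalli and Servedio [6], following Nazarov [19] and Klivans, O'Donnell and Servedio [12]. For a fixed error, they showed that $2^{O(n\log n)}$ half-spaces always suffice and that $2^{\Omega(\sqrt n)}$ are sometimes necessary. They also showed that $2^{\Theta(\sqrt n)}$ is the right order for the ball. This left open whether every convex set has an approximation of subexponential size. To our knowledge, neither general bound has been improved since.

For the volume, the subject is older. Macbeath [16] proved that the ball is the hardest body to approximate by inscribed polytopes with a given number of vertices. Ludwig, Schütt and Werner [15] found that dropping the inclusion constraint improves the error for the ball by a factor of order $n$. Kur [13] obtained the same gain for facets: for $N\ge10^n$, some polytope with $N$ facets approximates the ball with relative error at most $CN^{-2/(n-1)}$. For general bodies, the classical constructions [7] use $n^{O(n)}$ facets to reach a fixed error. It is natural to ask whether $2^{O(n)}$ facets always suffice.

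We answer both questions in the negative and give matching bounds. The method comes from statistics. George [10], Leung and Barron [14] and Dalalyan and Salmon [4] evaluate the risk of an exponentially weighted aggregate by Stein's lemma. The derivative of the weights produces the variance of the constituents under these weights, and the number of constituents enters only through an entropy term. Here the constituents are the normals to the facets, and their variance plays the role of curvature. Stein's lemma bounds the total curvature independently of the number of facets. The entropy term limits how well this curvature can follow an oscillating function.

### 1.2. Notation

We write $B$ for the Euclidean unit ball, $|A|$ for the volume of $A$ and $\gamma$ for the standard Gaussian measure. Let $\mathcal P_N$ be the class of intersections of at most $N$ closed half-spaces.

- $N_\gamma(n,\varepsilon)$ is the least $N$ such that every convex $K\subset\mathbb R^n$ admits $P\in\mathcal P_N$ with $\gamma(K\triangle P)\le\varepsilon$.
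- $N_{\rm vol}(n,\varepsilon)$ is the least $N$ such that every convex body $K\subset\mathbb R^n$ admits $P\in\mathcal P_N$ with $|K\triangle P|\le\varepsilon|K|$.

To treat the two models together, $\nu$ denotes the Lebesgue measure if $\theta=0$ and $\gamma$ if $\theta=1$. The same letter stands for the density. We put $A_r=\{x:x+rB\subset A\}$. The norm $\|\cdot\|$ of a multilinear form is its supremum over unit vectors. Constants $c,C,n_0,p_0$ are absolute unless stated otherwise, and may change from line to line.

### 1.3. Organization of the paper

Section 2 introduces the weights and states the theorems, which are discussed in Section 3. Section 4 constructs the hard sets and states the main estimate. Section 5 concludes. All proofs are in the Appendix.

## 2. Approximation by polyhedra: Main results

### 2.1. Exponential weights attached to a polyhedron

Consider constraints $\langle v_j,x\rangle\le a_j$, $j\le N$, with $|v_j|=1$. For $\beta>0$, set
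$$e_j(x)=e^{\beta(\langle v_j,x\rangle-a_j)},\qquad \Lambda=\sum_je_j,\qquad \pi_j=e_j/\Lambda,\qquad h=e^{-\Lambda}.$$
The function $h$ is a smooth, log-concave substitute for the indicator of the polyhedron. The aggregated normal and its variance are
$$\bar v=\sum_j\pi_jv_j,\qquad \operatorname{Var}_\pi=1-|\bar v|^2=\tfrac12\sum_{j,k}\pi_j\pi_k|v_j-v_k|^2 .$$
The next identity is our counterpart of [4, Lemma 2]. The bound it gives does not involve $N$.

**Lemma 1.** *Assume that $\max_j\langle v_j,x\rangle>0$ for $x\ne0$, and let $f(t)=\int\exp(-e^{-\beta t}\Lambda)\,d\nu$. Then $f$ is log-concave and*
$$\beta^2\int\Lambda^2h\operatorname{Var}_\pi d\nu=f''(0)+\theta\int(n-|x|^2)h\,d\nu\le\frac{f'(0)^2}{f(0)}+\theta\sqrt{2n}.$$

### 2.2. Main results

**Theorem 1.** *For every $\varepsilon_1<1/2$ there are $c>0$ and $n_0$, depending only on $\varepsilon_1$, such that for $n\ge n_0$ and $0<\varepsilon\le\varepsilon_1$,*
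$$(1/\varepsilon)^{cn}\le N_\gamma(n,\varepsilon)\le(6/\varepsilon)^{4n}.$$

**Theorem 2.** *For every $\varepsilon_1<1$ there are $c>0$ and $n_0$, depending only on $\varepsilon_1$, such that for $n\ge n_0$ and $0<\varepsilon\le\varepsilon_1$,*
$$(n/\varepsilon)^{cn}\le N_{\rm vol}(n,\varepsilon)\le(12n^2/\varepsilon)^n.$$

**Remark 1.** The thresholds $1/2$ and $1$ are optimal. One of the sets $\emptyset$ and $\mathbb R^n$ always has Gaussian error at most $1/2$, and $\emptyset$ has relative volume error $1$.

**Remark 2.** By Theorem 2, in high dimension some convex body has relative error above $0.99$ against every polytope with fewer than $n^{cn}$ facets. By [13], the ball reaches error $0.01$ with $2^{O(n)}$ facets. Hence Macbeath's theorem has no analogue for facets in arbitrary position.

## 3. Discussion

### 3.1. The barrier at $2^{\sqrt n}$

The earlier methods cannot give exponential lower bounds. For fixed $\varepsilon$, the low-degree approximation of [12] provides an $\varepsilon$-net of all convex sets with cardinality $\exp(n^{O(\sqrt n)})$. Counting arguments therefore stop at $n^{O(\sqrt n)}$ half-spaces. The convex influence used in [6] is $O(\log N)$ on $\mathcal P_N$, but it is $O(\sqrt n)$ for every set. The influence is the integral of the Laplacian of the indicator, up to sign and normalization. We use the whole Hessian and test it against a matrix that varies with the position.

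### 3.2. Relation to previous work and limits of the results

The decomposition of the Hessian in Appendix A.3 is a smooth version of the facet and ridge decompositions used for central limit theorems by Fang, Koike, Liu and Zhao [8] and by Gao and Zhang [9].

The upper bound in Theorem 1 is related to the sparsification of Gaussian suprema [5]. The idea of combining an interpolation with the Brascamp–Lieb inequality is due to Nadimpalli [18]. We add a volumetric covering and an anti-concentration bound, which make it apply to every convex set. The upper bound in Theorem 2 is classical. So is the type of estimate in Lemma 4, which we use only for very small $\varepsilon$.

The main contribution is the pair of lower bounds. They are existence statements, since the hard sets are random, and the constants are not optimized.

## 4. Random waves and hard convex sets

Let $p_0\le p\le n^{1/10}$. Let $\zeta$ be the centered stationary Gaussian field on $\mathbb R^n$ with covariance
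$$k(x-y)=\mathbb E\cos\langle\omega,x-y\rangle,\qquad \omega\text{ uniform on the sphere of radius }\sqrt p .$$
This is Berry's random wave [2]. Almost surely it is smooth, its derivatives have polynomial growth, and $\Delta\zeta=-p\zeta$. We consider only such realizations. Put
$$M(x)=\max_{0\le i\le3}\,n^{-1/2}(n/p)^{i/2}\|\nabla^i\zeta(x)\|.$$
For an absolute constant $b\ge1$, fixed in Lemma 2, call $\zeta$ *regular* if
$$\int M^2\mathbf 1_{\{M>b\}}e^{-|x|^2/3}dx\le e^{-602n}.$$
Regularity is used only through the implication
$$0\le g\le e^{600n-|x|^2/3}\quad\Longrightarrow\quad\int gM^i\le b^i\int g+e^{-2n},\qquad i=1,2.\tag{4.1}$$

The hard sets are sublevel sets of the function $F$ defined by
$$\lambda=\frac{\sqrt n}{200p},\qquad R_0(x)=\sup_y\Big\{\lambda\zeta(y)-\frac{|x-y|^2}4\Big\},$$
$$R=R_0-\mathbb ER_0(0),\qquad F(x)=\frac{|x|^2}2+R(x).$$
The function $F-|x|^2/4$ is a supremum of affine functions, hence convex. The field $(\zeta,R)$ is stationary.

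**Lemma 2.** *If $b$, $p_0$ and $n$ are large enough, the following hold.*

*(i) With probability at least $1-2e^{-10n}$, $\zeta$ is regular and $|R|\le n/4$ on $4\sqrt nB$.*

*(ii) For each $x$, the supremum defining $R_0(x)$ is a.s. attained. With probability at least $1-e^{-50n}$, every maximizer $y$ satisfies $k(x-y)\ge7/8$.*

*(iii) We have $\mathbb Ee^{tR(x)}\le e^{\lambda^2t^2/2}$ for all real $t$. Let $\xi$ belong to the closed linear span of the field, and put $\kappa(y)=\mathbb E\xi\zeta(y)$. If $g\in C^1$ and $|g(t)|+|g'(t)|\le Ce^{|t|}$, then, for a suitable maximizer $y^*$,*
$$\mathbb E[\xi g(R(x))]=\lambda\,\mathbb E[g'(R(x))\kappa(y^*)].$$

Our test function $\psi$ is defined by
$$p^2\psi\nu=\sum_{i,l}\partial_i\partial_l(\nu\,\partial_i\partial_l\zeta).$$
Thus $\psi=\zeta$ if $\theta=0$. If $\theta=1$, then $\int\psi\,d\gamma=0$ and
$$\psi=\zeta+p^{-1}\zeta+2p^{-1}\langle x,\nabla\zeta\rangle+p^{-2}\nabla^2\zeta[x,x].\tag{4.2}$$

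Finally, let $Q$ be the polytope defined by $\langle v,x\rangle\le4\sqrt n$, where $v$ runs over a $1/2$-net of the unit sphere with at most $5^n$ points. Then $4\sqrt nB\subset Q\subset8\sqrt nB$.

**Proposition 1.** *Let $n\ge n_0$ and let $\zeta$ be regular. Let $P\in\mathcal P_N$ satisfy $P\subset Q$, $\log N\le2n^2$ and $\nu(P)\ge1/4$. If $\nu(P_r)\ge\delta\nu(P)$ for some $r\in[1/n,1]$ and $\delta\in(0,1)$, then*
$$\Big|\frac1{\nu(P)}\int_P\psi\,d\nu\Big|\le C_\delta\,\frac{r^{-2}+\theta\sqrt n}{p\sqrt n}\Big(\frac{n+\log N}{n\log p}\Big)^{1/2}.$$

The sublevel sets of $F$ have a correlation with $\psi$ of the order of this bound without its last factor. An approximating polytope must therefore have $\log N\ge cn\log p$.

## 5. Summary and future work

The logarithm of the number of half-spaces needed in the worst case is of order $n\log(1/\varepsilon)$ for the Gaussian measure and $n\log(n/\varepsilon)$ for the volume. Three questions remain: the values of the constants, an explicit hard set, and the analogous problem for vertices. The unit ball of the nuclear norm is a possible candidate for the second, but our argument does not cover it.

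## Appendix: Proofs of main theorems

Throughout, $n$ is assumed to be large.

### A.1. Stein's lemma and other tools

Besides Gaussian integration by parts (Stein's lemma), Gaussian concentration and the Sudakov–Fernique inequality, we use the following facts.

- **(T1)** Marginals and convolutions of log-concave functions are log-concave. A density $e^{-U}$ with $U-a|x|^2/2$ convex has Poincaré constant at most $1/a$ [3].
- **(T2)** Convex sets have Gaussian surface area at most $4n^{1/4}$ [1]. Hence $\gamma(P\setminus P_r)\le4n^{1/4}r$ for convex $P$.
- **(T3)** If two log-concave probability densities on $\mathbb R^n$ satisfy $\int\min(f_1,f_2)\ge\delta$, their Poincaré constants differ by a factor depending only on $\delta$ [17, Section 5].
- **(T4)** Let $f_s$, $H(s)$ and $J(s)$ be the density, entropy and Fisher information of $X+\sqrt sZ$, where $\mathbb E|X|^2<\infty$ and $Z\sim\gamma$ is independent of $X$. Then $H'=J/2$ and $J'=-\int\|\nabla^2\log f_s\|_{\rm HS}^2f_s$ [21].

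**Proof of Lemma 1.** The function $e^{-\beta t}\Lambda(x)$ is jointly convex, so $f$ is log-concave by (T1). We have $\nabla h=-\beta\Lambda h\bar v$ and
$$\Delta h=\beta^2(\Lambda^2-\Lambda)h-\beta^2\Lambda^2h\operatorname{Var}_\pi .$$
The first term on the right integrates to $f''(0)$. Integration by parts gives $\int\Delta h\,d\nu=\theta\int(|x|^2-n)h\,d\nu$. The inequality follows from $ff''\le f'^2$ and $\operatorname{Var}_\gamma|x|^2=2n$. ∎

### A.2. Auxiliary results

**Proof of Lemma 2.** *Assertion (i).* For $i\le3$ and unit vectors $\tau_1,\dots,\tau_i$, the variance of $\nabla^i\zeta(x)[\tau_1,\dots,\tau_i]$ is at most $15(p/n)^i$. A $1/6$-net of the sphere gives
$$\mathbb P(M(x)>t)\le8\cdot13^{3n}e^{-nt^2/120}.$$
For large $b$, the integral defining regularity thus has expectation at most $e^{-612n}$. By Markov's inequality, $\zeta$ is regular with probability at least $1-e^{-10n}$.

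Let $\ell=\sqrt{n/p}$. Then $k(z)\ge1-|z|^2/(2\ell^2)$, so $\mathbb E(\zeta(y)-\zeta(y'))^2\le|y-y'|^2/\ell^2$. By the Sudakov–Fernique inequality,
$$S(t)=\sup_{|y|\le t\ell}(\zeta(y)-\zeta(0))\quad\text{satisfies}\quad\mathbb ES(t)\le t\sqrt n.$$
Apply Gaussian concentration on the balls $j\sqrt nB$, $j\ge1$. It shows that $\zeta$ has a.s. at most linear growth and that, with probability at least $1-e^{-10n}$,
$$|\zeta(y)|\le C\sqrt p\,(\sqrt n+|y|)\quad\text{for all }y.$$
On this event $|R_0|\le Cn/\sqrt p$ on $4\sqrt nB$. Since $\operatorname{Var}R_0(0)\le\lambda^2$, the same bound holds for $|\mathbb ER_0(0)|$. This proves (i) for large $p_0$.

*Assertion (ii).* Attainment follows from the linear growth. Take $x=0$. If a maximizer satisfies $t\ell/2<|y|\le t\ell$ with $t\in\{1,2,4,\dots\}$, then $\lambda S(t)\ge t^2\ell^2/16$, so $S(t)\ge12t^2\sqrt n$. The increments defining $S(t)$ have variance at most $t^2$, so this has probability at most $e^{-60t^2n}$. Outside these events $|y|\le\ell/2$, and then $k(y)\ge7/8$.

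*Assertion (iii).* The first claim is Gaussian concentration. Let $R^t$ be obtained by replacing $\zeta$ with $\zeta+t\kappa$, keeping the centering constant. The Cameron–Martin formula gives
$$\mathbb Eg(R^t(x))=\mathbb E\big[g(R(x))e^{t\xi-t^2\mathbb E\xi^2/2}\big].$$
Since $\kappa$ is bounded and continuous, $R^t(x)$ is uniformly Lipschitz in $t$. Its right derivative at $0$ is the largest value of $\lambda\kappa$ over the maximizers. Differentiating under the expectations proves the formula. ∎

The next lemma produces the factor $\log p$. Write $w_s$ for the convolution of $w$ with the $\mathcal N(0,sI)$ density.

**Lemma 3.** *If $w$ is log-concave, $w\le S$ and $m=\int w\in(0,\infty)$, then for $0<s<1$,*
$$s\log(1/s)\int\frac{|\nabla w_s|^2}{w_s}\le\int|x|^2w+3nm+2m\log(S/m).$$

**Proof.** We may assume $m=1$, and we use the notation of (T4). The matrix $A=-\nabla^2\log w_s$ is nonnegative by (T1). Also
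$$A=s^{-1}I-s^{-2}\operatorname{Cov}(X\mid X+\sqrt sZ)\preceq s^{-1}I.$$
Hence $-sJ'=s\int\operatorname{tr}(A^2)w_s\le\int\operatorname{tr}(A)w_s=J$, so $sJ(s)$ is nondecreasing. Therefore
$$sJ(s)\log(1/s)\le\int_s^1J=2H(1)-2H(s).$$
Finally, $H(s)\ge-\log S$ and $2H(1)\le n\log(2\pi)+\mathbb E|X|^2+n$. ∎

**Lemma 4.** *If $\varepsilon\le n^{-8}$, then $N_\gamma(n,\varepsilon)$ and $N_{\rm vol}(n,\varepsilon)$ are at least $\varepsilon^{-n/5}$.*

**Proof.** Let $P\in\mathcal P_N$ approximate $\sqrt nB$ in either model, and rescale both sets by $n^{-1/2}$. The origin is interior to $P$, since otherwise $P$ would miss half of the ball. Let $\|\cdot\|_P$ be the gauge of $P$.

For $\eta\le1/n$, call a unit direction $u$ bad if $|\|u\|_P-1|>\eta$. In either model, the conditional error along a bad direction is at least $c\eta$. So, with $\eta=C\varepsilon$, the bad directions have probability at most $10^{-3}$.

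Partition $B$ into at most $N+1$ convex cells on which $\|\cdot\|_P$ is linear. Draw $X$ uniformly in $B$, then $X'$ uniformly in the cell of $X$. For $s\le2/n$, the point $X_s=(1-s)X+sX'$ lies in that cell, and its density is at most $(1-s)^{-n}/|B|\le10/|B|$. Hence, with probability at least $1/2$, we have $|X|\ge1/2$ and none of $X_0,X_{1/n},X_{2/n}$ has a bad direction. On this event,
$$|X_0|-2|X_{1/n}|+|X_{2/n}|\le4\eta.$$
Let $d$ be the distance from $X'$ to the line $\mathbb RX$. The second derivative of $s\mapsto|X_s|$ is $|X|^2d^2/|X_s|^3\ge d^2/4$. It follows that $d\le\rho:=4n\sqrt\eta$.

A tube of radius $\rho$ around a diameter meets $B$ in volume at most $n\rho^{n-1}|B|$. Summing over the cells gives
$$1/2\le\mathbb P(d\le\rho)\le(N+1)n\rho^{n-1}.$$
Since $\rho\le\varepsilon^{1/4}$, the lemma follows. ∎

### A.3. Proof of Proposition 1

Add the constraints of $Q$ to those of $P$. This leaves $P$ unchanged and increases $\log N$ by at most $2n$. Take $\eta=e^{-10n}$ and $\beta=\eta^{-2}$, and define $e_j,\Lambda,h,f$ with the offsets $a_j-\eta$.

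*Step 1: smoothing.* For $|x|\ge16\sqrt n$, the constraints of $Q$ give $\Lambda\ge e^{|x|/4}\ge4|x|^2$. Hence
$$\max(\mathbf 1_P,e^{-\Lambda/2})\le e^{512n-2|x|^2}\quad\text{on }\mathbb R^n.\tag{A.1}$$
On $P_{2\eta}$ we have $1-h\le Ne^{-1/\eta}$. Outside $P$ we have $\Lambda\ge e^{1/\eta}$, so $h\le\exp(-e^{1/\eta}/2)e^{-\Lambda/2}$. The volume of $P\setminus P_{2\eta}$ is at most $2\eta$ times the surface area of $8\sqrt nB$, hence at most $e^{-6n}$. Thus
$$\int(1+|x|^2)|h-\mathbf 1_P|\,dx\le e^{-2n}.$$
Since $|\psi|\le4\sqrt n(1+|x|^2)M$, (4.1) and (A.1) give
$$\Big|\int(h-\mathbf 1_P)\psi\,d\nu\Big|\le e^{-n}.\tag{A.2}$$
Moreover, $f(0)\le2\nu(P)$ and $f(-r/2)\ge\nu(P_r)/2$. By log-concavity,
$$0\le f'(0)/f(0)\le2r^{-1}\log(4/\delta).\tag{A.3}$$

*Step 2: decomposition of the Hessian.* Put $q_j=\beta e_jh$, $u_j=\langle v_j,x\rangle$ and $\rho_{jk}=\langle v_j,v_k\rangle$. Then $\nabla h=-\sum_jq_jv_j$. Splitting $\nabla q_j$ along $v_j$ and $v_j^\perp$ gives
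$$\nabla^2h=-\sum_j(\partial_{v_j}q_j)\,v_j\otimes v_j+\beta^2h\sum_{j,k}e_je_k\,v_j\otimes(v_k-\rho_{jk}v_j).$$
In the last sum, the matrices indexed by $(j,k)$ and $(k,j)$ add up to
$$(1-\rho_{jk}^2)(\sigma\otimes\sigma-\tau\otimes\tau),$$
where $\sigma$ and $\tau$ are the unit vectors along $v_j+v_k$ and $v_j-v_k$. They vanish if $\rho_{jk}=\pm1$.

By the definition of $\psi$, we have $p^2\int\psi h\,d\nu=\int\langle\nabla^2\zeta,\nabla^2h\rangle d\nu$. Integrating the terms $\partial_{v_j}q_j$ by parts yields
$$p^2\int\psi h\,d\nu=\sum_j\int q_j\,\partial_{v_j}^3\zeta\,d\nu+\sum_\alpha\pm\int w^\alpha\,\partial^2_{\tau_\alpha}\zeta\,dx.\tag{A.4}$$
Here the $\tau_\alpha$ are constant unit vectors. The functions $w^\alpha$ are $(1-\rho_{jk}^2)\beta^2e_je_kh\nu$, taken twice for each pair $j<k$, and $\theta q_j(u_j)_\pm\nu$. There are at most $3N^2$ of them, and each is log-concave. By (A.1), both $W=\sum_\alpha w^\alpha$ and $\sum_jq_j$ are at most $e^{600n-|x|^2}$.

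*Step 3: total mass.* Since $1-\rho_{jk}^2\le|v_j-v_k|^2$,
$$\int W\le2\beta^2\int\Lambda^2h\operatorname{Var}_\pi d\nu+\theta\sum_j\int q_j|u_j|\,d\nu.$$
Suppose $\theta=1$. By Stein's lemma,
$$\sum_j\int q_ju_j\,d\gamma=\int(n-|x|^2)h\,d\gamma\le\sqrt{2n}.$$
The condition $\gamma(P)\ge1/4$ forces $a_j\ge-1$, so $q_j\le\beta e^{-\beta}$ on $\{u_j\le-3\}$. As $\sum_j\int q_j\,d\nu=f'(0)$, we get $\sum_j\int q_j(u_j)_-\,d\gamma\le3f'(0)+1$. In both models, Lemma 1 and (A.3) now give
$$\mathcal M:=1+\int W\le C_\delta\,\nu(P)(r^{-2}+\theta\sqrt n).\tag{A.5}$$

*Step 4: entropy.* Let $s=1/p$ and $m_\alpha=\int w^\alpha$, omitting the terms with $m_\alpha=0$. By concavity,
$$\sum_\alpha m_\alpha\log(1/m_\alpha)\le\mathcal M\log(3N^2)+1.$$
Splitting the integral at $|x|^2=1300n$ gives $\int|x|^2W\le Cn\mathcal M$. Lemma 3 with $S=e^{600n}$ therefore yields
$$I:=\sum_\alpha\int\frac{|\nabla w_s^\alpha|^2}{w_s^\alpha}\le\frac{Cp\,\mathcal M(n+\log N)}{\log p}.$$
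The function $\varphi=\partial^2_{\tau_\alpha}\zeta$ satisfies $\Delta\varphi=-p\varphi$, so $\varphi_s=e^{-1/2}\varphi$. Consequently,
$$\int w^\alpha\varphi=\sqrt e\int w_s^\alpha\varphi=\frac{\sqrt e}p\int\langle\nabla w_s^\alpha,\nabla\varphi\rangle .$$
We have $|\nabla\varphi|\le Mp^{3/2}/n$ and $W_s\le e^{600n-|x|^2/3}$. By the Cauchy–Schwarz inequality and (4.1), the second sum in (A.4) is bounded in absolute value by
$$\frac{\sqrt{ep}}n\Big(I\int W_sM^2\Big)^{1/2}\le\frac{Cp\,\mathcal M}n\Big(\frac{n+\log N}{\log p}\Big)^{1/2}.$$
By (4.1) and (A.3), the first sum is bounded by $C_\delta\nu(P)r^{-1}p^{3/2}/n$. Divide by $p^2\nu(P)$ and use (A.5). Since $p\log p\le n$, the first sum and the error (A.2) are absorbed in the claimed bound. ∎

### A.4. Proof of Theorem 1

**Lower bound for small $\varepsilon$.** Let $\varepsilon_0$ be a small absolute constant. By Lemma 4 we may assume $n^{-8}\le\varepsilon\le\varepsilon_0$. Take
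$$p=\min(\varepsilon^{-1/3},n^{1/10}),\qquad N=N_\gamma(n,\varepsilon).$$
If $\log N>n^2$, there is nothing to prove.

Let $U$ be independent of $\zeta$, with density $\varrho(u)=(1-|u-3|)_+$, and set
$$K=\{F\le n/2+\sqrt n\,U\},\qquad T_x=(F(x)-n/2)/\sqrt n.$$
By (4.2), the standard deviation $\sigma_x$ of $\psi(x)-\zeta(x)$ is at most $1/p+2|x|/\sqrt{np}+2|x|^2/(np)$. Hence $\|\sigma\|_{L^2(\gamma)}\le C/\sqrt p$ and $\mathbb E\|\psi\|^2_{L^2(\gamma)}\le4$.

Integrate out $U$ and apply Lemma 2(iii) with $\xi=\psi(x)$. Then $\kappa(y)\ge k(x-y)-\sigma_x$, and Lemma 2(ii) gives
$$\mathbb E\int_{K^c}\psi\,d\gamma\ge\frac\lambda{\sqrt n}\Big(\frac78\int\mathbb E\varrho(T_x)\,d\gamma(x)-2e^{-50n}-\frac C{\sqrt p}\Big)\ge\frac cp.\tag{A.6}$$
The last step holds because $(|x|^2-n)/(2\sqrt n)$ is asymptotically $\mathcal N(0,1/2)$ under $\gamma$, while for each $x$ the standard deviation of $R(x)/\sqrt n$ is at most $1/(200p)$.

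By Chebyshev's inequality, $\gamma(K^c)\le2/9+\gamma(R>\sqrt n/2)$. The last term has expectation at most $e^{-p^2}$. So the event
$$E=\{\zeta\text{ is regular and }\gamma(K)\ge1/2\}$$
fails with probability at most $2e^{-10n}+4e^{-p^2}$.

On $E$, approximate $K$ with $N$ half-spaces and intersect with $Q$. This gives $P\in\mathcal P_{N+5^n}$ with $\gamma(K\triangle P)\le2\varepsilon$, and in particular $\gamma(P)\ge1/4$. By (T2), Proposition 1 applies with $r=n^{-1/4}/32$ and $\delta=1/2$. Thus, on $E$,
$$\Big|\int_K\psi\,d\gamma\Big|\le\sqrt{2\varepsilon}\,\|\psi\|_{L^2(\gamma)}+\frac Cp\Big(\frac{n+\log N}{n\log p}\Big)^{1/2}.$$
Off $E$, bound the left side by $\|\psi\|_{L^2(\gamma)}$. Take expectations and compare with (A.6), using $\int\psi\,d\gamma=0$. This gives
$$c\le Cp^{-1/2}+C\Big(\frac{n+\log N}{n\log p}\Big)^{1/2}.$$
For small $\varepsilon_0$ and large $n$, it follows that $\log N\ge cn\log p\ge c'n\log(1/\varepsilon)$.

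**Lower bound for $\varepsilon_0\le\varepsilon\le\varepsilon_1$.** By monotonicity, it suffices to prove that $\liminf_n n^{-1}\log N_\gamma(n,\varepsilon_1)>0$. We use a cubic test function and Stein's method on Gaussian chaos; see [20].

On $\mathbb R^m$, let $\xi$ be proportional to $\sum_{i<j<l}\pm x_ix_jx_l$, with $\mathbb E_\gamma\xi^2=1$. Hoeffding's inequality and a net argument provide signs for which $\|\nabla^3\xi\|\le C/m$. Then $\|\nabla^2\xi(x)\|\le C|x|/m$. Put $\chi=(|x|^2-m)/\sqrt{2m}$, and let $Z$ be an independent standard normal variable.

*Claim. If $\Phi:\mathbb R^2\to\mathbb R$ is smooth and bounded with bounded derivatives, $P\in\mathcal P_N$ and $L=\log(mN)$, then*
$$\big|\mathbb E\,\mathbf 1_P\{\Phi(\chi,\xi)-\Phi(\chi,Z)\}\big|\le C_\Phi(L/m)^{1/10}.$$

To prove it, we may assume $L\le m$. The function
$$G(a,s)=\int_0^1\mathbb E\,\partial_2\Phi(a,us+\sqrt{1-u^2}Z)\,du$$
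is bounded with bounded derivatives, and it solves $sG-\partial_2G=\Phi(a,s)-\mathbb E\Phi(a,Z)$. Write $G$ also for $G(\chi,\xi)$. For smooth $g$ with bounded derivatives, two Gaussian integrations by parts give
$$\mathbb E[G\langle\nabla^2\xi,\nabla^2g\rangle]=\mathbb E[gD],\qquad D=6G\xi-4\langle\nabla G,\nabla\xi\rangle+\langle\nabla^2G,\nabla^2\xi\rangle.$$

The variable $|\nabla\xi|^2$ has mean $3$ and, by the Poincaré inequality, variance $O(1/m)$. The quadratic form $\|\nabla^2\xi\|_{\rm HS}^2$ has trace $6$ and norm $O(1/m)$, hence variance $O(1/m)$. Also $\Delta\xi=0$ and $\langle\nabla\chi,\nabla\xi\rangle=3\sqrt{2/m}\,\xi$. The remaining terms of the chain rule contain $\nabla^2\xi$ evaluated at $\nabla\chi$ and $\nabla\xi$, and are $O(m^{-1/2})$ in $L^2$. Therefore
$$D=6(\xi G-\partial_2G)+O_{L^2}(m^{-1/2}).$$

It remains to bound $\mathbb E[\mathbf 1_PD]$, which vanishes if $P=\mathbb R^m$. Set $\alpha=(L/m)^{1/5}$, $\eta=\alpha m^{-1/4}$ and $\beta=L/\eta$. Let
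$$g=\phi\big((\beta\eta)^{-1}\log\Lambda\big),$$
where $\phi$ is smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Then $g=\mathbf 1_P$ outside $P\setminus P_{2\eta}$. By (T2), $|\mathbb E(g-\mathbf 1_P)D|\le C_\Phi\sqrt\alpha$. Next,
$$\nabla^2g=\eta^{-2}\phi''\,\bar v\otimes\bar v+\frac{\beta\phi'}{2\eta}\sum_{j,k}\pi_j\pi_k(v_j-v_k)^{\otimes2}.$$
Hence $|\langle\nabla^2\xi,\nabla^2g\rangle|\le YW$, where
$$W=\eta^{-2}|\phi''|+\eta^{-1}\beta|\phi'|\operatorname{Var}_\pi$$
and $Y$ is the largest $|\nabla^2\xi[\tau,\tau']|$ with $\tau,\tau'$ among the $v_j$ and their normalized differences. As in Lemma 1, Stein's lemma gives
$$\mathbb EW\le C\eta^{-2}+|\mathbb E\Delta g|\le C\alpha^{-2}\sqrt m.$$
Also $W\le Cm^2$. The variable $Y$ is a maximum of the absolute values of at most $4N^4$ centered Gaussian variables, each with standard deviation at most $C/m$. Splitting at $Y=C'\sqrt L/m$, with $C'$ large, gives $\mathbb E[YW]\le C\alpha^{-2}\sqrt{L/m}=C\sqrt\alpha$. This proves the claim.

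For a small absolute $a>0$, the function $\chi+a\xi$ is convex on $2\sqrt mB$. Fix an integer $d$, let $m=\lfloor n/d\rfloor$, and take $d$ disjoint blocks $x^1,\dots,x^d$ of $m$ coordinates. Put $\vartheta(u)=\mathbb P(u+aZ\le t)$, with $t$ chosen so that $\mathbb E\vartheta(Z)=2^{-1/d}$. Define
$$K=\{x:\ |x^i|\le2\sqrt m\text{ and }(\chi+a\xi)(x^i)\le t\text{ for all }i\},\qquad\Pi=\prod_i\vartheta(\chi(x^i)).$$
The set $K$ is convex.

Suppose that $P\in\mathcal P_N$ and $\log N=o(n)$ along a subsequence. Applied to the whole space, the claim shows that $(\chi,\xi)$ converges in law to a standard normal pair. We may therefore approximate the indicators defining $K$ by smooth functions. Sections of $P$ belong to $\mathcal P_N$, so the claim can be applied one block at a time. We obtain
$$\gamma(P\cap K)=\mathbb E[\mathbf 1_P\Pi]+o(1),\qquad\gamma(K)=\mathbb E\Pi+o(1).$$
Thus
$$\gamma(K\triangle P)\ge\mathbb E\min(\Pi,1-\Pi)-o(1)=\tfrac12-\mathbb E|\Pi-\tfrac12|-o(1).$$

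As $n\to\infty$, we have $\mathbb E\Pi\to1/2$ and $\mathbb E\Pi^2\to(\mathbb E\vartheta(Z)^2)^d$. The quantity $\mathbb E(1-\vartheta(Z))^2$ is the probability that two normal variables with correlation $1/(1+a^2)<1$ both exceed $t$. As $d\to\infty$, this is $o(1/d)$, and so $(\mathbb E\vartheta(Z)^2)^d\to1/4$. For $d$ large in terms of $\varepsilon_1$, the error therefore eventually exceeds $\varepsilon_1$. This proves the lower bound.

**Upper bound.** We first show that slopes can be moved at a dimension-free cost; see Section 3.2 for the origin of this step. Let
$$\Psi(x)=\max_j(\langle t_j,x\rangle-c_j)$$
be a finite maximum and let $|z_j|\le\eta$. We claim that some maximum $\widetilde\Psi$ of affine functions with slopes $t_j+z_j$ satisfies
$$\|\Psi-\widetilde\Psi\|_{L^2(\gamma)}\le2\eta.\tag{A.7}$$
Consider
$$\Psi_s(x)=\beta^{-1}\log\sum_j\exp\{\beta(\langle t_j+sz_j,x\rangle-c_j(s))\},$$
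with exponential weights $\pi_j$. Let $c_j(0)=c_j$ and $c_j'(s)=\langle z_j,m_j\rangle$, where $m_j=\int x\pi_j\,d\gamma/\int\pi_j\,d\gamma$. By Stein's lemma, $m_j=\int\nabla\pi_j\,d\gamma/\int\pi_j\,d\gamma$, which is bounded. It is also smooth in $(s,c)$, so the differential equation has a solution on $[0,1]$.

Now $\partial_s\Psi_s=\sum_j\pi_j\langle z_j,x-m_j\rangle$. Each $\pi_j$ is log-concave, so Jensen's inequality and (T1) give
$$\|\partial_s\Psi_s\|^2_{L^2(\gamma)}\le\sum_j\int\pi_j\langle z_j,x-m_j\rangle^2d\gamma\le\eta^2.$$
Taking $\beta$ large proves (A.7).

Let $K$ be convex with $\gamma(K)>\varepsilon$; otherwise take $P=\emptyset$. At a cost of $\varepsilon/18$, we may assume that $K$ is a bounded polytope. Let $x_0$ be the barycenter of $\gamma$ conditioned on $K$. Then $|x_0|\le\varepsilon^{-1/2}$. One-dimensional marginals of this measure have density at most $(\varepsilon\sqrt{2\pi})^{-1}$. By Grünbaum's inequality for log-concave measures [11, Lemma 5.4], they give mass at least $1/e$ to each side of the mean. Hence $x_0+(\varepsilon/2)B\subset K$.

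Let $T=(K-x_0)^\circ$ and $\Psi(x)=\max_{t\in T}\langle t,x-x_0\rangle$. Then $K=\{\Psi\le1\}$ and $\Psi$ is $(2/\varepsilon)$-Lipschitz. The Poincaré and Chebyshev inequalities give $\mathbb E_\gamma\Psi\le1+2\varepsilon^{-3/2}$. So $T$ has Gaussian width at most $5\varepsilon^{-3/2}$.

Take $\eta=\varepsilon^2/(54\sqrt n)$. By Urysohn's inequality applied to $T+(\eta/2)B$, the set $T$ has an $\eta$-net of cardinality at most
$$(1+1080\varepsilon^{-7/2})^n\le(6/\varepsilon)^{4n}.$$
Move the vertices of $T$ to this net, apply (A.7), and put $P=\{\widetilde\Psi\le1\}$.

The divergence theorem gives
$$s\frac d{ds}\gamma(\Psi\le s)=\int_{\{\Psi\le s\}}(n-\langle x,x-x_0\rangle)\,d\gamma\le3\sqrt{n/\varepsilon}.$$
With $u=\varepsilon^{3/2}/(18\sqrt n)$, we conclude that
$$\gamma(K\triangle P)\le\gamma(|\Psi-1|\le u)+4\eta^2/u^2\le\varepsilon/2+4\varepsilon/9.$$
Adding the initial $\varepsilon/18$ completes the proof. ∎

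### A.5. Proof of Theorem 2

**Upper bound.** By John's theorem, we may assume $B\subset K\subset nB$. Let $T$ be an $\eta$-net of $K^\circ$ with $\eta=\varepsilon/(4n^2)$ and at most $(3/\eta)^n$ points. Since $B\subset nK^\circ$, we have $(1-n\eta)K^\circ\subset\operatorname{conv}T$. Hence $K\subset T^\circ\subset(1-n\eta)^{-1}K$, and $|T^\circ\setminus K|\le\varepsilon|K|$.

**Lower bound.** By Lemma 4 and monotonicity, it suffices to prove that $N_{\rm vol}(n,\varepsilon_1)\ge n^{cn}$. Take
$$p=n^{1/10},\qquad K=\{F\le n/2\},\qquad V=|\sqrt nB|\ge4^n.$$

*Step 1: choice of the wave.* Let $g(t)=(1-2t/n)_+^{n/2}$ and write $R=R(0)$. Stationarity and Lemma 2(iii) give
$$\mathbb E|K|=V\,\mathbb Eg(R),\qquad-\mathbb E\int_K\zeta=\lambda V\,\mathbb E[|g'(R)|k(y^*)].$$
By convexity, $\mathbb Eg(R)\ge1$. Outside an event of probability at most $2e^{-50n}$, we have $k(y^*)\ge7/8$ and $R\ge-n/2$, and the latter implies $|g'(R)|\ge g(R)/2$. On the exceptional event, use $\max(g(R),|g'(R)|)\le e^{|R|}$ and the Cauchy–Schwarz inequality. It follows that $\mathbb E[|g'(R)|k(y^*)]\ge0.4\,\mathbb Eg(R)$. Thus
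$$Y=-\int_K\zeta-\frac{\lambda|K|}4-\frac{\lambda V}{10}\quad\text{satisfies}\quad\mathbb EY\ge\frac{\lambda V}{20}.$$

For $|x|^2\ge2n$, Lemma 2(iii) gives $\mathbb P(x\in K)^{1/4}\le e^{-|x|^2}$. The Minkowski and Hölder inequalities then yield $(\mathbb EY^2)^{1/2}\le e^nV$. Hence $Y>0$ for some realization in the event of Lemma 2(i). Fix such a realization. Then
$$\tfrac12\sqrt nB\subset K\subset2\sqrt nB,\qquad\frac1{|K|}\int_K\zeta\le-\frac\lambda4.\tag{A.8}$$
Also $\lambda V/10\le\int_K|\zeta|\le\sqrt n(b|K|+1)$ by (4.1), so $|K|\ge2^n$.

*Step 2: transfer to the polytope.* Let $\delta=1-\varepsilon_1$ and $N=N_{\rm vol}(n,\varepsilon_1)$. Approximate $K$ with $N$ half-spaces and intersect with $Q\supset K$. We obtain $P\in\mathcal P_{N+5^n}$ with
$$P\subset Q,\qquad|P\cap K|\ge\delta|K|,\qquad|P|\le2|K|.$$

The function $H=n/2-F$ is concave and vanishes on $\partial K$. For $z\in\partial K$ and $s\in[0,1]$,
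$$0\le H(sz)\le-(1-s)H(2z)\le8n(1-s).$$
For $X$ uniform in $K$, the variable $n(1-\|X\|_K)$ is dominated by a standard exponential variable. Hence $\int_Ke^{H/16}\le2|K|$.

Let $\mu$ be the probability density proportional to $e^{H/16}\mathbf 1_K$. It is at least $1/(2|K|)$ on $K$, so its overlap with each of the uniform laws on $K$ and $P$ is at least $\delta/2$. By (T1), its Poincaré constant is at most $32$. By (T3), both uniform laws have Poincaré constant at most $C_\delta$.

By (4.1), the averages of $|\nabla\zeta|^2$ over $K$ and $P$ are at most $Cp$. The averages of $\zeta$ over $K$ and $P$ are therefore both within $C_\delta\sqrt p$ of its average over $K\cap P$. Since $\sqrt p=o(\lambda)$, (A.8) gives
$$\Big|\frac1{|P|}\int_P\zeta\Big|\ge\frac\lambda8=\frac{\sqrt n}{1600p}.\tag{A.9}$$

*Step 3: conclusion.* The surface area of $P\cap K$ is at most that of $K$, which is at most $2\sqrt n|K|$ by (A.8). For $r=\delta/(4\sqrt n)$ we obtain
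$$|P_r|\ge|(P\cap K)_r|\ge\delta|K|/2\ge\delta|P|/4.$$
The upper bound already proved gives $\log N\le n^2$. Proposition 1, with $\theta=0$, bounds the left side of (A.9) by
$$C_\delta\frac{\sqrt n}p\Big(\frac{n+\log N}{n\log p}\Big)^{1/2}.$$
Hence $n+\log N\ge c_\delta n\log n$, which proves the theorem. ∎
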